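\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{df}[thm]{Definition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newcommand{\F}{{\cal F}}
\newcommand{\G}{{\cal G}}
\newcommand{\Hc}{{\cal H}}
\newcommand{\Lc}{{\cal L}}
\newcommand{\A}{{\mathbf A}}
\newcommand{\Pb}{{\mathbf P}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\pp}{{\rm pr}}

\begin{document}

\title{Characteristic cycles in the Frobenius limit\\
and the direct image of a constructible sheaf}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f\colon X\to S$ be a morphism of smooth varieties in characteristic $p$ and let $\F$ be a constructible \'etale sheaf on $X$. We show that the characteristic cycle of the pull-back of $\F$ by a high power of the Frobenius of $S$ is, after normalization, independent of the power. The limit is a cycle on $T^*X\times T^*S$. It satisfies a Sard theorem: its image in $T^*S$ has dimension at most $\dim S$.

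We deduce a formula for the characteristic cycle of $Rf_*\F$ for every proper $f$. It is an equality of cycles and needs no hypothesis on the singular support. We also prove a Milnor formula for non-isolated singularities and a microlocal characterization of local acyclicity over a base of any dimension.
\end{abstract}

To a constructible complex $\F$ on a smooth variety $X$ in characteristic $p>0$, Beilinson \cite{Be} attached a closed conical subset $SS\F\subset T^*X$ of dimension $\dim X$, and Saito \cite{CC} attached a cycle $CC\F$ supported on it. Over the complex numbers, the corresponding invariants are compatible with every proper morphism $f\colon X\to S$ in a strong sense. The direct image $f_\circ SS\F\subset T^*S$ is isotropic, hence of dimension at most $d=\dim S$, and the cycle $CC\,Rf_*\F$ equals the intersection-theoretic direct image $f_!CC\F$, see \cite[Chapters VIII and IX]{KS}.

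In characteristic $p$, Sard's theorem fails and $f_\circ SS\F$ can be all of $T^*S$. Saito \cite{cond} proved the equality $CC\,Rf_*\F=f_!CC\F$ for projective varieties under the hypothesis $\dim f_\circ SS\F\leqq d$. Abe \cite{Abe} proved it without this hypothesis, as an equality in ${\rm CH}_d(f_\circ SS\F)[\frac1p]$. A cohomological form is due to Saito, Xiong and Yang \cite{SXY}. When the hypothesis fails, such an equality of classes does not determine the cycle $CC\,Rf_*\F$. In fact no formula in terms of $CC\F$ can do so: Example \ref{exnot} gives two sheaves with the same characteristic cycle whose direct images have different ones. A second defect, of the same origin, is that a locally acyclic morphism need not be transversal to the singular support.

We show that both defects disappear in a limit. For a power $q$ of $p$, let $S^{1/q}\to S$ be the $q$-th power Frobenius. It does not change the \'etale site, but it changes the characteristic cycle. Regard $\F$ as a complex on $X\times S$ by means of the graph of $f$. Let $\F_q$ be its pull-back to $X\times S^{1/q}$, and let $\rho\colon T^*X\times T^*S^{1/q}\to T^*X\times T^*S$ be the Frobenius on the second factor. We prove in Theorem \ref{thmlim} that
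$$
CC(\F,f)=q^{-d}\rho_*CC\F_q,\qquad SS(\F,f)=\rho(SS\F_q)
$$
are independent of $q$ for $q$ large. Their formation is \'etale local on $X$. The main results are the following.

The morphism $f$ is universally locally acyclic relatively to $\F$ {\em if and only if} $SS(\F,f)$ lies over the $0$-section of $T^*S$ (Theorem \ref{thmla}). For every $f$ and $\F$, the closure $\Sigma$ of the image of $SS(\F,f)$ in $T^*S$ satisfies the Sard inequality
$$
\dim\Sigma\leqq\dim S
\leqno{\rm(\ref{eqSard})}
$$
(Theorem \ref{thmSard}). If $f$ is proper on the support of $\F$, we have an equality of {\em cycles}
$$
CC\,Rf_*\F=\pp_{2*}\,0_X^!\,CC(\F,f),
\leqno{\rm(\ref{eqmain})}
$$
where $0_X^!$ is the intersection with the $0$-section of $T^*X$ (Corollary \ref{cormain}). If the limit is replaced by the cycle for $q=1$, the right hand side is the class $f_!CC\F$ considered before.

We deduce (\ref{eqmain}) from a local statement, Theorem \ref{thmMil}. For a suitably general function $g$ on $S$, the singularities of $g\circ f$ need not be isolated, and the total dimension of the vanishing cycles is then represented by a complex on $X$. We show that its characteristic cycle is the slice of $CC(\F,f)$ by $dg$. Only the index formula, and none of the direct image theorems quoted above, is needed to pass from there to (\ref{eqmain}).

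The idea of the proof is that a partial Frobenius is a change of weights. By \cite{SXY}, the singular support and the characteristic cycle are read off from the deformation to the normal cone of the diagonal. For $\F_q$, this amounts to deforming the $X$-direction with a parameter $t$ and the $S$-direction with $t^q$. All the $\F_q$ are thus governed by a single family with two parameters, restricted to the arcs $(t,t^q)$. Orgogozo's theorem on nearby cycles over general bases \cite{Or} shows that these arcs give the same answer for large $q$.

Several ingredients come from earlier work. For $S$ a curve, Saito \cite{cond} showed that local acyclicity implies transversality after a sufficiently ramified base change, using alterations and stable reduction. Theorem \ref{thmla} is a counterpart of this in any dimension, with a different proof. The Radon transform argument in Section \ref{sSard} is Beilinson's \cite{Be}, carried out with parameters. The deformation by Artin--Schreier sheaves in Section \ref{sMil} is due to Laumon \cite{La} and is also basic in \cite{Abe}. Non-isolated singularities are studied by means of non-acyclicity classes in \cite{YZ}, see also \cite{BXY}. Singular supports in families over a dense open subset of the base are studied in \cite{HY}. The limit is analogous to the two-step filtrations in Laurent's second microlocalization of ${\cal D}$-modules \cite{Lr}.

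The article builds on \cite{CC} and on the two comparison theorems of the preprint \cite{SXY}, stated below as Theorem \ref{thmSXY}. It does not give an effective bound for the $q$ at which the limit is reached, nor a closed formula for $CC(\F,f)$ in terms of equations defining $\F$ and $f$.

The sections are organized as follows. Section \ref{sw} compares Frobenius twists, weighted specialization and iterated specialization. Section \ref{slim} constructs the limit and proves the criterion for local acyclicity. Section \ref{sSard} proves the Sard inequality. Section \ref{sMil} contains the Milnor formula, the direct image formula and examples.

\tableofcontents

\section{Specialization with weights}\label{sw}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$. Varieties are separated schemes of finite type over $k$, and smooth varieties are equidimensional. Unless otherwise stated, $\Lambda$ is a finite field of characteristic $\ell\neq p$ and a {\em complex} is an object of $D^b_c(-,\Lambda)$. Extending $\Lambda$ changes neither $SS$ nor $CC$, so we fix a non-trivial character $\psi\colon{\mathbf F}_p\to\Lambda^\times$. We write $\Lc(g)$ for the Artin--Schreier sheaf of a function $g$. We have $\Lc(g^p)=\Lc(g)$. Nearby cycles are taken at a geometric generic point, and we forget the Galois action.

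We use the following facts on a complex $\F$ on a smooth variety $X$ of dimension $n$. By \cite{Be}, the set $SS\F$ is purely of dimension $n$. If a pair $X\gets W\to Y$ is $SS\F$-transversal, then $W\to Y$ is universally locally acyclic relatively to the pull-back of $\F$. We have $SSh^*\F=h^\circ SS\F$ for smooth $h$. We have $SS\,Rf_*\F\subset f_\circ SS\F$ for proper $f$, with equality for a closed immersion.

By \cite[Theorem 5.9]{CC}, if $C\supset SS\F$ is closed, conical and purely of dimension $n$, then $CC\F$ is the unique $\Z[\frac1p]$-linear combination of the components of $C$ such that
\begin{equation}
-\dim{\rm tot}\,\phi_x(\F,h)=(CC\F,dh)_x
\label{eqSaito}
\end{equation}
for every locally defined function $h$ and every point $x$ that is at most an isolated $C$-characteristic point of $h$. The cycle $CC\F$ is additive in $\F$. If $\F$ is perverse, it is effective with support $SS\F$ \cite[Proposition 5.14]{CC}. If the support of $\F$ is proper, we have
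\begin{equation}
\chi(X,\F)=(CC\F,T^*_XX).
\label{eqind}
\end{equation}
This is \cite[Theorem 7.13]{CC} in the projective case, and is proved in general in \cite{Abe} and \cite{SXY}. As in \cite{cond} and \cite{Abe}, direct images of cycles carry no sign.

\subsection{Nearby cycles along arcs of high contact}

Let $B={\rm Spec}\,k[t_1,t_2]$ and let $B^\circ\subset B$ be the locus $t_1t_2\neq0$. Let $M\to B$ be a morphism of finite type, $M^\circ$ the inverse image of $B^\circ$, and $M_0$ the fiber at the origin. An {\em arc of weight} $w\geqq1$ is a morphism
$$
\gamma\colon\A^1\to B,\qquad\gamma(t)=(at,bt^w),\qquad a,b\in k^\times.
$$
Pull-back by $\gamma$ followed by nearby cycles at $t=0$ gives a functor $\Psi_\gamma\colon D^+(M^\circ)\to D^+(M_0)$.

Consider the valuation of rank $2$ of $k(t_1,t_2)$ given by the order in $t_2$ followed by the order in $t_1$. Let $R$ be the ring of an extension of this valuation to an algebraic closure. The scheme ${\rm Spec}\,R$ consists of a generic point $\eta$, an intermediate point $\tau$ and a closed point. The localization $R_2$ at $\tau$ is the absolute integral closure of the strict henselization of $k[t_1,t_2]_{(t_2)}$. The quotient $R_1=R/\tau$ is that of the henselization of $k[t_1]_{(t_1)}$. Classical nearby cycles over $R_2$ and $R_1$ define functors
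$$
D^+(M^\circ)\overset{\Psi_2}\longrightarrow D^+(M_\tau)\overset{\Psi_1}\longrightarrow D^+(M_0).
$$

\begin{pr}\label{prarc}
Let $\G$ be a complex on $M^\circ$. There exists an integer $w_0$ such that, for every arc $\gamma$ of weight $w\geqq w_0$, the functors $\Psi_\gamma$ and $\Psi_1\Psi_2$ are joined by a chain of morphisms of triangulated functors with the following properties.

{\rm 1.} Each morphism in the chain is an isomorphism on $\G$.

{\rm 2.} The chain is defined for all finite coefficient rings killed by a power of $\ell$, compatibly with restriction of scalars.

{\rm 3.} For a complex ${\cal E}$ on $M$, the chain is compatible with the adjunction morphisms from ${\cal E}|_{M_0}$ to the values of the functors on ${\cal E}|_{M^\circ}$.
\end{pr}

The last step of the proof is the factorization property of nearby cycles that also appears in \cite{Sal} and \cite{EX}.

\begin{proof}
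Extend $\G$ by zero to $M$. By \cite[Th\'eor\`emes 2.1, 8.1]{Or}, there is a modification $B'\to B$ such that the complex $R\Psi\G$ of nearby cycles for $M\times_BB'\to B'$ is constructible and commutes with every base change. These properties persist on a further modification. So we may assume that $B'$ is smooth and is the blow-up of an ideal $(P_1,\ldots,P_r)$ with finitely many zeros.

Let $z\in B'$ be the point above the origin on the strict transform of the axis $t_2=0$, and let $B'_{(z)}$ be the strict localization. For a geometric point $u$ of $B'_{(z)}$ above $B^\circ$, let
$$
M\times_BB'_{(u)}\overset{j_u}\longrightarrow M\times_BB'_{(z)}\overset i\longleftarrow M_0
$$
be the canonical morphisms and set $\Psi_u=i^*Rj_{u*}j_u^*$. The stalk of $\Psi_u\G$ at $x$ is the stalk of $R\Psi\G$ at $x\gets u$. The ring $R$ is strictly henselian and has center $z$ on $B'$. Hence we have a morphism ${\rm Spec}\,R\to B'_{(z)}$, and $\eta$ is a geometric generic point of $B'_{(z)}$.

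By constructibility, there is a dense open subset $U\subset B^\circ$ over which $B'\to B$ is an isomorphism and which has the following property. For $u$ above $U$, the cospecialization $\Psi_u\G\to\Psi_\eta\G$ is an isomorphism. Let $P\neq0$ be a polynomial vanishing outside $U$, and let $e$ be the least order at $t_1=0$ of the $P_i(t_1,0)$. Take $w_0>\max(e,\deg P)$.

Let $\gamma$ be an arc of weight $w\geqq w_0$. Since $P_i(\gamma(t))\equiv P_i(at,0)$ modulo $t^{e+1}$, the lifting of $\gamma$ to $B'$ passes through $z$. Distinct monomials of $P$ give distinct powers of $t$, so $P(\gamma(t))\neq0$. Thus the geometric generic point of $\gamma$ defines a point $u$ of $B'_{(z)}$ above $U$.

Let $j_0\colon M_\eta\to M_{R_2}$ and $j_1\colon M_{R_2}\to M_R$ be the open immersions, and set $\Psi_R=i^*Rj_{1*}Rj_{0*}$. Base change, cospecialization and restriction to $M_\tau$ give the chain
$$
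\Psi_\gamma\longleftarrow\Psi_u\longrightarrow\Psi_\eta\longrightarrow\Psi_R\longrightarrow\Psi_1\Psi_2.
$$
It has the properties 2 and 3 by construction. The first and the third arrows are isomorphisms on $\G$ because $R\Psi\G$ commutes with base change. The second is one by the choice of $U$.

The fiber of the last arrow is $i^*Rj_{1*}j_{0!}\G_\eta$. Its stalk at $x$ is the stalk at $x\gets\tau$ of the nearby cycles of $\G$ over $R$. These commute with the base change to $R_1$, over which $\G$ vanishes. Hence the fiber is $0$.
\end{proof}

\subsection{Microlocalization and partial Frobenius}\label{ssmu}

Let $V$ and $S$ be smooth varieties of dimensions $m$ and $d$. Set $X=V\times S$ and $n=m+d$. For a power $q$ of $p$, let $S^{1/q}$ be the base change of $S$ by the automorphism $a\mapsto a^{1/q}$ of $k$. The relative Frobenius $S^{1/q}\to S$ is a finite flat radicial $k$-morphism of degree $q^d$. We have $T^*S^{1/q}=(T^*S)^{1/q}$. Set $X_q=V\times S^{1/q}$, and let
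$$
\pi\colon X_q\to X,\qquad\rho\colon T^*X_q=T^*V\times T^*S^{1/q}\to T^*V\times T^*S=T^*X
$$
be the identity on the first factor and the Frobenius on the second. The degree of $\rho$ is $q^{2d}$.

\begin{df}
For a complex $\F$ on $X$, we set $\F_q=\pi^*\F$ and
\begin{equation}
SS_q\F=\rho(SS\F_q),\qquad CC_q\F=q^{-d}\rho_*CC\F_q.
\label{eqCCq}
\end{equation}
\end{df}

In the rest of this subsection, we allow $\Lambda$ to be a finite local ring and $\F$ to be of finite tor-dimension. The cycle $CC\F$ is then that of the reduction of $\F$ to the residue field.

For a smooth variety $Y$, let $D(Y)\to\A^1$ be the deformation of $Y\times Y$ to the normal bundle $TY$ of the diagonal. We apply the previous subsection to
$$
M=D(V)\times D(S)\to B,\qquad M^\circ=X\times X\times B^\circ,\qquad M_0=TX.
$$
For a complex $\Hc$ on $X\times X$, we apply $\Psi_\gamma$ and $\Psi_1\Psi_2$ to its pull-back to $M^\circ$ and denote the results by $\nu_\gamma\Hc$ and $\nu_\infty\Hc$. For $\gamma(t)=(t,t^w)$, we write $\nu_w\Hc$. Thus $\nu_1$ is Verdier's specialization along the diagonal $\delta\colon X\to X\times X$. Let $\mu_w$ be the composition of $\nu_w$ with the Fourier transform from $TX$ to $T^*X$, taken without shift.

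The diagonal lifts to a closed immersion $X\times B\to M$. By the adjunction morphisms, $\nu_\gamma\delta_*\Lambda$ and $\nu_\infty\delta_*\Lambda$ are identified with the constant sheaf on the $0$-section. Hence $\mu_w\delta_*\Lambda=\Lambda$.

Let $K_X=\Lambda(n)[2n]$ be the dualizing complex and set
$$
\Hc_\F=R{\cal H}om(\pp_1^*\F,R\pp_2^!\F)=D_X\F\boxtimes\F.
$$
The identity of $\F$ and the evaluation define morphisms
\begin{equation}
\delta_*\Lambda\to\Hc_\F\to\delta_*K_X.
\label{eqker}
\end{equation}
Applying $\mu_w$, we get $\Lambda\to\mu_w\Hc_\F\to\Lambda(n)[2n]$ on $T^*X$. If $C_w\F$ denotes the closure of the support of $\mu_w\Hc_\F$, these two morphisms define a class
$$
c_w\F\in H^{2n}_{C_w\F}(T^*X,\Lambda(n)).
$$

\begin{thm}[Saito--Xiong--Yang \cite{SXY}]\label{thmSXY}
We have $C_1\F=SS\F$, and $c_1\F$ is the cycle class of $CC\F$.
\end{thm}

By purity, the cohomology group in question is the free $\Lambda$-module on the components of $SS\F$.

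\begin{lm}\label{lmFr}
For every power $q$ of $p$, we have $C_q\F=SS_q\F$, and $c_q\F$ is the cycle class of $CC_q\F$.
\end{lm}

\begin{proof}
The Frobenius $D(S^{1/q})=D(S)^{1/q}\to D(S)$ lies over $t\mapsto t^q$. For $\gamma(t)=(t,t^q)$, it therefore induces a universal homeomorphism
$$
D(X_q)=D(V)\times_{\A^1}D(S^{1/q})\longrightarrow M\times_{B,\gamma}\A^1
$$
over $\A^1$. It is $\pi\times\pi$ over $t\neq0$. Over $t=0$, it is the Frobenius on the second factor of $TV\times TS^{1/q}$. So $\nu_1(\pi\times\pi)^*\Hc$ is the pull-back of $\nu_q\Hc$, functorially in $\Hc$.

The pairing between $TX$ and $T^*X$ pulls back to $\langle v,\xi\rangle+\langle v',\sigma\rangle^q$, where $(v,\xi)$ are the variables on $V$ and $(v',\sigma)$ those on $S^{1/q}$. Since $\Lc(g^q)=\Lc(g)$, we obtain
$$
\mu_1(\pi\times\pi)^*\Hc=\rho^*\mu_q\Hc.
$$

As $\pi$ is a universal homeomorphism, we have $\pi^*=R\pi^!$. The sequence (\ref{eqker}) for $\F_q$ is the pull-back of that for $\F$, if $K_{X_q}$ is identified with $\pi^*K_X$ by the trace morphism. Under the trivializations by $\Lambda(n)[2n]$, this trace morphism is the multiplication by $\deg\pi=q^d$. Theorem \ref{thmSXY} for $\F_q$ now gives
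$$
\rho^{-1}C_q\F=SS\F_q,\qquad\rho^*c_q\F=q^d\cdot{\rm cl}(CC\F_q).
$$
The map $\rho^*$ is bijective on cohomology, and $\rho^*\rho_*=q^{2d}$ on cycles. The assertion follows.
\end{proof}

\section{The Frobenius limit}\label{slim}

We keep the notation $X=V\times S$ of Section \ref{ssmu}. The coefficient ring is again a finite field.

\subsection{Stabilization}

We call a closed subset of $T^*V\times T^*S$ {\em biconical} if it is stable under the homotheties of each of the two factors.

\begin{thm}\label{thmlim}
Let $\F$ be a complex on $V\times S$. For $q$ sufficiently large, the subset $SS_q\F$ and the cycle $CC_q\F$ are independent of $q$ and biconical. For such $q$, the set $SS_q\F$ is the closure of the support of the Fourier transform of $\nu_\infty\Hc_\F$.
\end{thm}

\begin{proof}
We apply Proposition \ref{prarc} to the pull-back of $\Hc_\F\oplus\delta_*\Lambda$ to $M^\circ$. For every arc $\gamma$ of weight $w\geqq w_0$, we get an isomorphism $\nu_\gamma\Hc_\F\simeq\nu_\infty\Hc_\F$. By Lemma \ref{lmFr}, this proves the last assertion, and shows that $SS_q\F$ is independent of $q\geqq w_0$.

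The group ${\mathbf G}_m^2$ acts on $M$ over $X\times X$. It rescales $(t_1,t_2)$, and it acts on $M_0=TV\times TS$ by the inverse homotheties of the two factors. The element $(a,b)$ takes the arc $(t,t^w)$ to the arc $(at,bt^w)$. Hence the isomorphism class of $\nu_\infty\Hc_\F$ is invariant under ${\mathbf G}_m^2(k)$. So $SS_q\F$ is biconical, and so is each of its components.

It remains to prove that $CC_q\F$ stabilizes. This cycle is additive in $\F$. The class of $\F$ in the Grothendieck group is a linear combination of classes of sheaves $j_!{\cal E}$, where $j$ is an immersion and ${\cal E}$ is defined by a representation of a finite Galois group. The decomposition homomorphism of a finite group is surjective \cite[Theorem 33]{Se}. So, after enlarging $\Lambda$, we may assume that $\F=j_!{\cal E}$ and that the representation lifts to a lattice over the ring of integers ${\cal O}$ of an $\ell$-adic field with residue field $\Lambda={\cal O}/{\mathfrak m}$.

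For $r\geqq1$, let $\F^{(r)}$ be the extension by zero of the reduction of this lattice modulo ${\mathfrak m}^r$. The three terms of (\ref{eqker}) for $\F^{(r)}$ are successive extensions of copies of the corresponding terms for $\F$. By Proposition \ref{prarc}.1 and \ref{prarc}.2, the chain joining $\nu_q$ to $\nu_\infty$ consists of isomorphisms on these three terms, for every $q\geqq w_0$ and with $w_0$ {\em independent of $r$}. By Proposition \ref{prarc}.3, it induces the identity on the two outer terms. Consequently $c_q\F^{(r)}$ is independent of $q\geqq w_0$.

By Lemma \ref{lmFr}, the coefficients of $CC_q\F$ and $CC_{q'}\F$ are congruent modulo ${\mathfrak m}^r$ for all $q,q'\geqq w_0$ and all $r$. They lie in $\Z[\frac1p]\subset{\cal O}$, so they are equal.
\end{proof}

\begin{df}\label{dflim}
{\rm 1.} We denote by $SS_\infty\F$ and $CC_\infty\F$ the values of $SS_q\F$ and $CC_q\F$ for large $q$. We denote by $\Sigma\F\subset T^*S$ the closure of the image of $SS_\infty\F$ under the second projection.

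{\rm 2.} Let $f\colon Y\to S$ be any morphism of smooth varieties, $\Gamma\colon Y\to Y\times S$ its graph, and $\F$ a complex on $Y$. We set $SS(\F,f)=SS_\infty\Gamma_*\F$ and $CC(\F,f)=CC_\infty\Gamma_*\F$.
\end{df}

We state the results for a product. They apply to an arbitrary morphism through its graph.

The following properties hold at each finite level, hence in the limit. The set $SS_\infty\F$ is purely of dimension $m+d$, and $CC_\infty\F$ is a $\Z[\frac1p]$-linear combination of its components. If $\F$ is perverse, the cycle is effective with support $SS_\infty\F$. Both are \'etale local on $V\times S$. If $i\colon S\to S'$ is a closed immersion of smooth varieties, then
\begin{equation}
SS_\infty(1\times i)_*\F=(1\times i)_\circ SS_\infty\F,\qquad\Sigma(1\times i)_*\F=i_\circ\Sigma\F.
\label{eqimm}
\end{equation}
The set $\Sigma\F$ is conical by Theorem \ref{thmlim}.

\subsection{Local acyclicity}

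\begin{thm}\label{thmla}
For a complex $\F$ on $V\times S$, the following conditions are equivalent.

{\rm (1)} The projection $V\times S\to S$ is universally locally acyclic relatively to $\F$.

{\rm (2)} $\Sigma\F$ is contained in the $0$-section of $T^*S$.

{\rm (3)} The projection $V\times S^{1/q}\to S^{1/q}$ is $SS\F_q$-transversal for all large $q$.

{\rm (4)} This projection is $SS\F_q$-transversal for some $q$.
\end{thm}

\begin{proof}
The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) are clear. The implication (4)$\Rightarrow$(1) holds because local acyclicity is invariant under universal homeomorphisms.

We show (1)$\Rightarrow$(2). Set $N=V\times V\times D(S)$ and $N'=V\times D(S)$. Let $\alpha\colon N\to N'$ be the projection forgetting the second copy of $V$. The pull-back of $\Hc_\F$ to $N$ is $\alpha^*{\cal A}\otimes{\cal B}$. Here ${\cal A}$ is the pull-back of $D_X\F$ by the first projection $N'\to X$, and ${\cal B}$ is the pull-back of $\F$ by the second projection $N\to X$. Let $\Psi$ denote the nearby cycles for the parameter $t_2$ of $D(S)$.

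The morphism $N'\to X\times\A^1$ is smooth, so $\Psi{\cal A}={\cal A}|_{t_2=0}$. The morphism $\alpha$ is a base change of $V\times S\to S$. By (1), it is universally locally acyclic relatively to ${\cal B}$. By \cite[Proposition 2.10]{App}, the functor $\alpha^*(-)\otimes{\cal B}$ then commutes with the direct image by the inclusion of the generic fiber. This remains true after every finite extension of the trait. Passing to the limit, we get
$$
\Psi(\alpha^*{\cal A}\otimes{\cal B})=(\alpha^*{\cal A}\otimes{\cal B})|_{t_2=0}.
$$
The two projections $D(S)\to S$ agree on the fiber $TS$. Hence this complex on $V\times V\times TS$ is a pull-back from $V\times V\times S$.

Over $t_1\neq0$ we have $M=N\times{\mathbf G}_m$. Nearby cycles commute with change of traits \cite[Proposition 3.7]{TF}. So $\Psi_2\Hc_\F$ is the pull-back of the complex just computed. By smooth base change, $\nu_\infty\Hc_\F=\Psi_1\Psi_2\Hc_\F$ is a pull-back by $TV\times TS\to TV\times S$. Its Fourier transform is therefore supported on $T^*V\times T^*_SS$, and (2) follows from Theorem \ref{thmlim}.
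\end{proof}

Under these conditions, $CC_\infty\F$ is a cycle on the relative cotangent bundle $T^*V\times S$. It interpolates the characteristic cycles of the fibers.

\begin{cor}\label{corfib}
Assume that the conditions of Theorem {\rm\ref{thmla}} hold. Let $i_s\colon s\to S$ be a closed point over which the fiber of $SS_\infty\F$ has dimension at most $m$. Then
$$
CC(\F|_{V\times s})=(-1)^d\,i_s^!\,CC_\infty\F.
$$
\end{cor}

\begin{proof}
Let $i_z\colon z\to S^{1/q}$ be the point above $s$. For large $q$, the immersion $V\times z\to X_q$ is properly $SS\F_q$-transversal. By \cite[Theorem 7.6]{CC}, the left hand side equals $(-1)^di_z^!CC\F_q$. The inverse image of $s$ in $S^{1/q}$ has length $q^d$. So the projection formula gives $i_s^!CC_q\F=i_z^!CC\F_q$.
\end{proof}

\section{The Sard inequality}\label{sSard}

\begin{thm}\label{thmSard}
Let $\F$ be a complex on $V\times S$.

{\rm 1.} We have
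\begin{equation}
\dim\Sigma\F\leqq\dim S.
\label{eqSard}
\end{equation}

{\rm 2.} If a pair $S\gets W\to Y$ of morphisms of smooth varieties is $\Sigma\F$-transversal, then $V\times W\to Y$ is universally locally acyclic relatively to the pull-back of $\F$.

{\rm 3.} If the support of $\F$ is proper over $S$, then $SS\,R\pp_{2*}\F\subset\Sigma\F$.
\end{thm}

\begin{proof}
1. We may assume that $S$ is affine. Choose an immersion $S\to\Pb=\Pb^N$ with $N>d$ that is the composition of an immersion with a Veronese embedding of degree at least $3$. Let $\Pb^\vee$ be the dual projective space and let
$$
\Pb\overset a\longleftarrow Q\overset{b}\longrightarrow\Pb^\vee
$$
be the universal hyperplane. We identify $Q$ with the projectivization $\Pb(T^*\Pb)$. For a closed conical subset $C\subset T^*S$, let $\widetilde C\subset S\times_\Pb T^*\Pb$ be its inverse image.

Let $\G$ be the extension of $\F$ by zero to $V\times\Pb$. Consider the Radon transform with parameters in $V$ and its inverse:
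$$
\G'=R(1\times b)_*(1\times a)^*\G,\qquad\G''=R(1\times a)_*(1\times b)^*\G'.
$$
By Radon inversion, there is a distinguished triangle whose terms are $\G''$, a shift and twist of $\G$, and a pull-back from $V$. The singular support of a pull-back from $V$ lies over the $0$-section of $T^*\Pb$. The Frobenius morphisms of $\Pb$, $Q$ and $\Pb^\vee$ commute with $a$ and $b$. So the whole construction commutes with the passage to $\G_q$.

By generic local acyclicity \cite[Th\'eor\`eme 2.13]{TF}, there is a dense open subset $U\subset\Pb^\vee$ such that $V\times U\to U$ is universally locally acyclic relatively to $\G'$. By Theorem \ref{thmla}, the set $\Sigma\G'$ is contained in the $0$-section over $U$.

Let $(\xi,\sigma)\in T^*V\times T^*_s\Pb$ be a point of $SS_\infty\G$ with $\sigma\neq0$. It lies in $SS_\infty\G''$. We apply the estimates for the singular support of a smooth pull-back and of a proper direct image to the Frobenius twists, for one large $q$. They give a point $(s,H)\in Q$ and a covector $\sigma'\in T^*_H\Pb^\vee$ such that
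$$
(\xi,\sigma')\in SS_\infty\G',\qquad a^*\sigma=b^*\sigma'\ \text{ in }T^*_{(s,H)}Q.
$$
The second condition says that $(\sigma,-\sigma')$ is conormal to $Q\subset\Pb\times\Pb^\vee$. It implies that $\sigma'\neq0$ and that $(s,H)$ is the point of $\Pb(T^*\Pb)$ defined by $\sigma$. Hence $H\notin U$. By (\ref{eqimm}), we conclude that
\begin{equation}
b\bigl(\Pb(\widetilde{\Sigma\F})\bigr)\subset\Pb^\vee\setminus U.
\label{eqnd}
\end{equation}

Suppose that $\Sigma\F$ has an irreducible component $C$ of dimension greater than $d$. Then $Y=\Pb(\widetilde C)$ is irreducible of dimension $\dim C+N-d-1\geqq N$. By (\ref{eqnd}), its image in $\Pb^\vee$ has dimension $e<N$. So $Y\times_{\Pb^\vee}Y$ has a component of dimension at least $2\dim Y-e$. This number exceeds $\dim Y$, so the component is not contained in the diagonal.

On the other hand, our embedding separates the $1$-jets at any two distinct points. For such an embedding and any irreducible cone $C$, the complement of the diagonal in $Y\times_{\Pb^\vee}Y$ has dimension at most $2\dim Y-N$, by \cite[Lemma 4.3]{Be}, see also \cite[Section 3.3]{CC}. This contradicts $e<N$.

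2. For large $q$, the set $SS\F_q$ is contained in $T^*V\times(\Sigma\F)^{1/q}$. Hence the pair $V\times S^{1/q}\gets V\times W^{1/q}\to Y^{1/q}$ is $SS\F_q$-transversal. We conclude by the invariance of local acyclicity under universal homeomorphisms.

3. Local acyclicity is preserved by proper direct images. So $R\pp_{2*}\F$ is micro-supported on $\Sigma\F$ by 2.
\end{proof}

\section{The Milnor formula and the direct image}\label{sMil}

\subsection{Non-isolated singularities}

For a complex $\F$ on a variety $Y$ and a function $h$ on $Y$, we define a complex on $Y$ by
$$
\Theta_h\F=\Psi\bigl(\F\otimes\Lc(h/t)\bigr).
$$
The nearby cycles are taken at $t=0$ for the projection $Y\times\A^1\to\A^1$. The functor $\Theta_h$ commutes with proper direct images. The following consequence of Laumon's theory is also used in \cite{Abe}. It shows that $\Theta_h\F$ represents the total dimension of the vanishing cycles.

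\begin{lm}\label{lmLa}
Let $y\in Y$ be a closed point. If $\phi_y(\F,h)=0$, then $(\Theta_h\F)_y=0$. In general, we have
$$
\chi\bigl((\Theta_h\F)_y\bigr)=-\dim{\rm tot}\,\phi_y(\F,h).
$$
\end{lm}

\begin{proof}
Adding a constant to $h$ does not change $\Theta_h\F$, so we may assume that $h(y)=0$. Let ${\cal E}$ be the direct image of $\F$ by the morphism $Y_{(y)}\to\A^1_{(0)}$ of strict localizations. Nearby cycles over a regular base of dimension $1$ commute with every base change \cite{Or}. So the direct image of $\F$ by $(Y\times\A^1)_{(y,0)}\to(\A^1\times\A^1)_{(0,0)}$ is the pull-back of ${\cal E}$. By the projection formula, we get $(\Theta_h\F)_y=(\Theta_x{\cal E})_0$, where $x$ is the coordinate of $\A^1$.

The functor ${\cal E}\mapsto(\Theta_x{\cal E})_0$ annihilates constant sheaves. It sends the extension by zero of a Galois representation $E$ to its local Fourier transform ${\cal F}^{(0,\infty')}E$, placed in degree $1$. This transform has rank $\dim{\rm tot}\,E$, see \cite[2.3 and Th\'eor\`eme 2.4.3]{La}. The cone of the morphism from the constant complex ${\cal E}_0$ to ${\cal E}$ is the extension by zero of $\phi_y(\F,h)$. Both assertions follow.
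\end{proof}

If $Y$ is smooth and $y$ is at most an isolated characteristic point of $h$, then Lemma \ref{lmLa} and (\ref{eqSaito}) give
\begin{equation}
\chi\bigl((\Theta_h\F)_y\bigr)=(CC\F,dh)_y.
\label{eqTh}
\end{equation}

We return to $X=V\times S$. For $\sigma\in T^*S$, let $C_\sigma\subset T^*V$ denote the fiber of $SS_\infty\F$ over $\sigma$. It is conical by Theorem \ref{thmlim}. We regard functions on $V$ or $S$ as functions on $X$.

\begin{thm}\label{thmMil}
Let $\F$ be a complex on $V\times S$, let $g$ be a function on $S$, and let $s\in S$ be a closed point. Set $\sigma=dg(s)$. Assume that $dg(s')\notin\Sigma\F$ for $s'\neq s$, and that $\dim C_\sigma\leqq m$. Then $\Theta_g\F$ is supported on $V\times s$. Regarding it as a complex on $V$, we have an equality
\begin{equation}
CC\,\Theta_g\F=dg^!\,CC_\infty\F
\label{eqMil}
\end{equation}
of cycles on $T^*V$, where $dg^!$ denotes the intersection with $T^*V\times dg(S)$.
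\end{thm}

\begin{proof}
The assertion on the support follows from Theorem \ref{thmSard}.2 and Lemma \ref{lmLa}. The intersection of $SS_\infty\F$ with $T^*V\times dg(S)$ is $C_\sigma\times\{\sigma\}$. It is a proper intersection by assumption. So the right hand side of (\ref{eqMil}) is a cycle of dimension $m$ supported on $C_\sigma$.

Let $C\subset T^*V$ be a closed conical subset, purely of dimension $m$, that contains both $SS\,\Theta_g\F$ and the support of this cycle. Let $h$ be a function on an open subset of $V$, and let $v$ be at most an isolated point of $dh^{-1}(C)$. The set $C_\sigma$ is a proper intersection in a smooth variety, so it is empty or purely of dimension $m$. We may therefore assume that $C\supset C_\sigma$. By the uniqueness in (\ref{eqSaito}) and by (\ref{eqTh}), it suffices to prove
\begin{equation}
\chi\bigl((\Theta_h\Theta_g\F)_v\bigr)=(CC_\infty\F,\,dh\times dg)_{(v,s)}.
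\label{eqred}
\end{equation}
We replace $V$ by the domain of $h$.

We apply Proposition \ref{prarc} to $M=X\times B$ and
$$
\G=\F\otimes\Lc(h/t_1+g/t_2).
$$
The sheaf $\Lc(h/t_1)$ is locally constant over $t_1\neq0$. By \cite[Proposition 3.7]{TF}, the complex $\Psi_2\G$ is the pull-back of $\Theta_g\F\otimes\Lc(h/t_1)$. Hence $\Psi_1\Psi_2\G=\Theta_h\Theta_g\F$.

Let $g'$ be the function on $S^{1/q}$ deduced from $g$ by base change. The pull-back of $g$ to $S^{1/q}$ is $g'^q$, and $\Lc(g'^q/t^q)=\Lc(g'/t)$. For $\gamma(t)=(t,t^q)$, this gives $\pi^*\Psi_\gamma\G=\Theta_{h+g'}\F_q$. For large $q$, we thus have
\begin{equation}
\pi^*\Theta_h\Theta_g\F\simeq\Theta_{h+g'}\F_q.
\label{eqiter}
\end{equation}

Take $q$ so large that $SS_q\F=SS_\infty\F$ and $CC_q\F=CC_\infty\F$ as well. Let $z\in S^{1/q}$ be the point above $s$. The morphism $\rho$ maps the section $d(h+g')$ onto the section $dh\times dg$, with degree $q^d$. Hence $(v,z)$ is at most an isolated characteristic point of $h+g'$ for $\F_q$. Since $\rho$ is flat and radicial of degree $q^{2d}$, we also have
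$$
\rho^*[dh\times dg]=q^d\,[d(h+g')].
$$
By (\ref{eqiter}), (\ref{eqTh}) and the projection formula, the left hand side of (\ref{eqred}) equals
$$
(CC\F_q,\,d(h+g'))_{(v,z)}=q^{-d}\,(\rho_*CC\F_q,\,dh\times dg)_{(v,s)}.
$$
This is the right hand side of (\ref{eqred}).
\end{proof}

The Sard inequality provides enough functions to which the theorem applies.

\begin{lm}\label{lmtest}
Let $C$ be a $d$-dimensional component of $\Sigma\F$ and let $\sigma\in T^*_sS$ be a general closed point of $C$. Then there is a function $g$ on an open neighborhood of $s$ such that $dg(s)=\sigma$ and the assumptions of Theorem {\rm\ref{thmMil}} hold on this neighborhood.
\end{lm}

\begin{proof}
Since $\dim SS_\infty\F=m+d$, its fiber over a general point of $C$ has dimension at most $m$. We may assume that $S$ is affine. Let $g_0$ be a function with $dg_0(s)=\sigma$. Choose a finite-dimensional space $E$ of functions vanishing to order $2$ at $s$, such that $E\to T^*_{s'}S$ is surjective for every $s'\neq s$. Then the morphism
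$$
(S\setminus s)\times E\to T^*S,\qquad(s',e)\mapsto d(g_0+e)(s')
$$
is smooth. By (\ref{eqSard}), the inverse image of $\Sigma\F$ has dimension at most $\dim E$. For a general $e$, the differential of $g=g_0+e$ therefore meets $\Sigma\F$ in finitely many points. We remove from $S$ those different from $s$.
\end{proof}

If $\F$ is perverse, the right hand side of (\ref{eqMil}) is effective and non-zero for such a $g$. So $g$ is not locally acyclic relatively to $\F$. In this case, none of the $d$-dimensional components of $\Sigma\F$ can be omitted in Theorem \ref{thmSard}.2.

\subsection{The direct image}

Assume that the support of $\F$ is proper over $S$. Intersection with $T^*_VV\times T^*S$ defines a class
$$
0_V^!\,CC_\infty\F\in{\rm CH}_d\bigl(SS_\infty\F\cap(T^*_VV\times T^*S)\bigr)[\textstyle\frac1p].
$$
The scheme on the right is proper over $\Sigma\F$. By the Sard inequality, ${\rm CH}_d(\Sigma\F)$ is the free abelian group on the $d$-dimensional components of $\Sigma\F$. So $\pp_{2*}0_V^!CC_\infty\F$ is a well-defined {\em cycle} on $T^*S$.

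\begin{thm}\label{thmpush}
If the support of $\F$ is proper over $S$, we have an equality of cycles
\begin{equation}
CC\,R\pp_{2*}\F=\pp_{2*}\,0_V^!\,CC_\infty\F.
\label{eqpush}
\end{equation}
\end{thm}

\begin{proof}
By Theorem \ref{thmSard}.3, both sides are linear combinations of the $d$-dimensional components of $\Sigma\F$. Let $C$ be one of them. Choose $\sigma$ and $g$ as in Lemma \ref{lmtest}, with $\sigma$ on no other component, and shrink $S$ accordingly. Since $(C,dg)_s>0$, it suffices to show that the two sides have the same intersection number with $dg$ at $s$.

The complex $\Theta_g\F$ has proper support on $V$. We have
\begin{align*}
(CC\,R\pp_{2*}\F,dg)_s
&=\chi\bigl((\Theta_gR\pp_{2*}\F)_s\bigr)&&\text{by (\ref{eqTh})}\\
&=\chi(V,\Theta_g\F)&&\text{by proper base change}\\
&=\deg 0_V^!\,CC\,\Theta_g\F&&\text{by (\ref{eqind})}\\
&=\deg 0_V^!\,dg^!\,CC_\infty\F&&\text{by (\ref{eqMil}).}
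\end{align*}
Refined Gysin maps commute with each other and with proper push-forward \cite[Theorems 6.2, 6.4]{Fu}. So the last number equals $(\pp_{2*}0_V^!CC_\infty\F,dg)_s$.
\end{proof}

Applying the theorem to a graph, we obtain the formula announced at the beginning.

\begin{cor}\label{cormain}
Let $f\colon X\to S$ be any morphism of smooth varieties and let $\F$ be a complex on $X$ whose support is proper over $S$. Then
\begin{equation}
CC\,Rf_*\F=\pp_{2*}\,0_X^!\,CC(\F,f)
\label{eqmain}
\end{equation}
as cycles on $T^*S$. In particular, the right hand side has integer coefficients.
\end{cor}

\subsection{Examples}

\begin{ex}{\rm
Let $f\colon X=S^{1/p}\to S$ be the Frobenius and let $\F=\Lambda$. Then $f_\circ SS\F$ is all of $T^*S$. The morphism $f$ is universally locally acyclic but, for $d>0$, is not $SS\F$-transversal.

For $q\geqq p^2$, the reduced inverse image of the graph $\Gamma$ in $X\times S^{1/q}$ is the graph of the Frobenius $S^{1/q}\to X$. This morphism has degree $(q/p)^d$ and its differential vanishes. Let $Z\subset T^*X\times T^*S$ consist of the covectors $(\xi,0)$ at the points of $\Gamma$. We find
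$$
CC(\Lambda,f)=(-1)^dp^{-d}\,[Z].
$$
Thus denominators do occur. The set $\Sigma$ is the $0$-section, and $\Gamma\to S$ has degree $p^d$. So (\ref{eqmain}) gives $CC\,Rf_*\Lambda=(-1)^d[T^*_SS]$.
}\end{ex}

In the next two examples, $p$ is odd, $D\subset\A^2$ is the line $x=0$, and Artin--Schreier sheaves are extended by zero across $D$. Suppose that $h$ has a pole of order at most $r$ along $D$, with $r\geqq2$, and that $x^rdh$ restricts on $D$ to a nowhere vanishing section $\omega$ of $T^*\A^2|_D$. Then, by \cite[Theorem 7.14]{CC}, we have
$$
CC\Lc(h)=[T^*_{\A^2}\A^2]+r\,[D\cdot\omega],
$$
where $D\cdot\omega$ is the line bundle on $D$ spanned by $\omega$.

\begin{ex}\label{exnot}{\rm
The sheaves
$$
\F_1=\Lc(y/x^{p^2}),\qquad\F_2=\Lc(y/x^{p^2}+1/x^{p+2})
$$
have the same characteristic cycle $[T^*_{\A^2}\A^2]+p^2[D\cdot dy]$, since $p+3<p^2$. Let $f\colon\A^2\to\A^2$ be the finite morphism $(x,y)\mapsto(x^p,y)$. In the coordinates of the target, we have $f_*\F_1=\Lc(y/x^p)$ and $f_*\F_2=\Lc(y/x^p+1/x^{p+2})$. Hence
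$$
CCf_*\F_1=[T^*_{\A^2}\A^2]+p\,[D\cdot dy],\qquad
CCf_*\F_2=[T^*_{\A^2}\A^2]+(p+3)\,[D\cdot dx].
$$
So neither the cycle $CCf_*\F$ nor its support is determined by $CC\F$ and $f$. By Corollary \ref{cormain}, the limit $CC(\F,f)$ distinguishes the two sheaves.
}\end{ex}

\begin{ex}{\rm
Let $V$ be the $y$-line, $S$ the $x$-line and $\F=\Lc(y/x^p)$. Then $\F_q=\Lc(y/z^{pq})$, where $x=z^q$. We get
$$
CC_\infty\F=[T^*_{\A^2}\A^2]+p\,[D\cdot dy].
$$
So $\F$ is universally locally acyclic over $S$. The fiber of $SS_\infty\F$ over $x=0$ is all of $T^*V$, while the restriction of $\F$ to $x=0$ vanishes. Thus the dimension hypothesis in Corollary \ref{corfib} cannot be dropped.
}\end{ex}

\end{document}
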